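\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\amod}{\mathfrak{mod}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\op}{\mathrm{op}}

\title{Isomorphisms of asymptotically rigid mapping class groups: Higman-Thompson groups and Andrews-Curtis moves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

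\maketitle

\begin{abstract}
We study the isomorphism problem for asymptotically rigid mapping class groups of planar trees and for their unbraided versions. For a large family of trees with finitely many cone types, we prove that a complete invariant is given by the Andrews-Curtis class of a marked balanced presentation read from the tree. As an application, we solve the isomorphism problem for the Higman-Thompson groups of the circle: $T_{n,m}\simeq T_{r,s}$ if and only if $n=r$ and $\gcd(m,n-1)=\gcd(s,n-1)$. We also prove the conjecture of Genevois, Lonjou and Urech that the braided groups $\mathrm{br}T_{n,m}$ are pairwise non-isomorphic. Finally, we show that the isomorphism problem for trees with finitely many cone types is undecidable, and that one of its special cases is equivalent to the stable Andrews-Curtis conjecture.
\end{abstract}

\tableofcontents

\section{Introduction}

Higman \cite{Higman} and Brown \cite{Brown} placed Thompson's groups $V$ and $T$ in two families $V_{n,m}$ and $T_{n,m}$, where $n\geq 2$ is the branching number of a forest and $m\geq 1$ is its number of roots. Deciding when two members of such a family are isomorphic has proved difficult. For $V_{n,m}$, Higman found the invariants $n$ and $\gcd(m,n-1)$ in 1974, and Pardo \cite{Pardo} showed in 2011 that they are complete. Matsumoto and Matui \cite{MM,Matui} then explained this result through symbolic dynamics: the analogues of $V$ attached to shifts of finite type are classified by an abelian group, an element of this group, and a sign. These isomorphisms disregard the order of the Cantor set, and for $T_{n,m}$ the problem has remained open. For instance, it is pointed out in \cite{GLU3} that one does not know whether $T_{n,m}$ and $T_{n,n-1-m}$ are isomorphic.

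The same problem arises for braided groups. Following Funar and Kapoudjian \cite{FK}, Genevois, Lonjou and Urech \cite{GLU1} attach a group $\amod(A)$ to every locally finite planar tree $A$. One thickens $A$ into a surface made of one punctured polygon per vertex, and $\amod(A)$ consists of the mapping classes that send almost every polygon to a polygon. When one vertex has valence $m$ and the others have valence $n+1$, the result is the \emph{braided Higman-Thompson group} $\mathrm{br}T_{n,m}$, an extension of $T_{n,m}$ by the infinite braid group $B_\infty$. Many of these groups are distinguished in \cite{GLU1} by their torsion. In \cite{GLU3} it is proved, for parameters at least $2$, that $\mathrm{br}T_{n,m}\simeq \mathrm{br}T_{r,s}$ forces $r=n$ and $s\in\{m,n-1-m\}$, and it is conjectured that $s=m$. The main question of \cite{GLU3} is broader: \emph{when do two trees have isomorphic asymptotically rigid mapping class groups?}

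We show that these questions are governed by the deformation theory of $2$-complexes. Call a rooted planar tree \emph{finite-state} if it is infinite and locally finite, has no isolated end, and if the planar subtrees hanging at its vertices fall into finitely many isomorphism types. Take one letter $a$ for each infinite type, and record the children of a vertex of this type by a word $\varphi(a)=b_1\cdots b_l\,\zeta^k$, where the central symbol $\zeta$ counts punctures. The root gives one more word $w$. We call $\varphi$ an \emph{arboreal presentation}, as in \cite{GLU2}, and $w$ a \emph{baseword}. The pair determines the group, which we denote by $\amod(\varphi,w)$. Setting $\zeta=1$, i.e.\ forgetting the punctures, gives an unbraided group $T(\varphi,w)$ of homeomorphisms of the circle. For example, $\varphi(a)=a^n\zeta$ and $w=a^m\zeta$ give $\mathrm{br}T_{n,m}$ and $T_{n,m}$.

The relations $a=\varphi(a)$ define a semigroup $M(\varphi)$. They also form a group presentation $P(\varphi)$, which is \emph{balanced}: it has one relator for each letter. The \emph{Andrews-Curtis moves} on balanced presentations are recalled in Section~\ref{sec:AC}; we always allow stabilisations and changes of basis. A sequence of such moves is an \emph{even equivalence} if it contains an even number of inversions of generators and relators.

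\begin{definition}\label{def:flexible}
An arboreal presentation $\varphi$ is \emph{flexible} if $M(\varphi)$ is a group and if some letter $e$ satisfies $\varphi(e)=eue$ for a word $u$ of length at least one.
\end{definition}

Our main result is the following classification, in which $\op$ means that words are read backwards.

\begin{thm}\label{thm:main}
Let $\varphi,\psi$ be flexible arboreal presentations, and let $w,v$ be basewords that are central in $M(\varphi),M(\psi)$. The groups $\amod(\varphi,w)$ and $\amod(\psi,v)$ are isomorphic if and only if an even equivalence sends $(P(\varphi),w)$ to $(P(\psi),v)$ or to $(P(\psi^\op),v^\op)$. The same holds for $T(\varphi,w)$ and $T(\psi,v)$ after setting $\zeta=1$.
\end{thm}

The ``only if'' part does not need the letter $e$; see Theorem~\ref{thm:rigidity}. Our first two applications settle the problems mentioned above.

\begin{thm}\label{thm:HT}
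Let $n,r\geq 2$ and $m,s\geq 1$. The Higman-Thompson groups $T_{n,m}$ and $T_{r,s}$ are isomorphic if and only if $n=r$ and $\gcd(m,n-1)=\gcd(s,n-1)$.
\end{thm}

\begin{thm}\label{thm:brHT}
Let $n,r\geq 2$ and $m,s\geq 1$. The braided Higman-Thompson groups $\mathrm{br}T_{n,m}$ and $\mathrm{br}T_{r,s}$ are isomorphic if and only if $(n,m)=(r,s)$.
\end{thm}

So $T_{5,1}\simeq T_{5,3}$, although their braided versions differ. Theorem~\ref{thm:brHT} proves \cite[Conjecture~1.2]{GLU3}.

These two theorems only involve presentations of cyclic groups. However, every balanced presentation occurs as an invariant.

\begin{thm}\label{thm:universal}
From every finite balanced group presentation $P$ one can compute a finite-state tree $A(P)$, with unbraided group $T(P)$, such that the following are equivalent:
\begin{itemize}
\item $P$ and $Q$ are evenly equivalent;
\item $\amod(A(P))$ and $\amod(A(Q))$ are isomorphic;
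\item $T(P)$ and $T(Q)$ are isomorphic.
\end{itemize}
\end{thm}

This has two consequences for the general question of \cite{GLU3}. The first is that it has no effective answer.

\begin{cor}\label{cor:undecidable}
No algorithm decides, given two finite-state trees $A$ and $A'$, whether $\amod(A)$ and $\amod(A')$ are isomorphic.
\end{cor}

The second concerns the stable Andrews-Curtis conjecture \cite{AC}, according to which every balanced presentation of the trivial group can be moved to the empty presentation $\emptyset$. By \cite{Wright}, this amounts to saying that every finite contractible $2$-complex $3$-deforms to a point. Set $d(P)=\det(-E)$, where $E$ is the matrix of exponent sums of $P$. For a presentation of the trivial group, one can always arrange that $d(P)=1$ by inverting a relator.

\begin{cor}\label{cor:AC}
A balanced presentation $P$ of the trivial group with $d(P)=1$ satisfies the stable Andrews-Curtis conjecture if and only if $\amod(A(P))\simeq\amod(A(\emptyset))$, if and only if $T(P)\simeq T(\emptyset)$.
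\end{cor}

We do not decide the conjecture. The corollary shows that any counterexample is detected by the isomorphism type of an explicit group acting on the circle.

\paragraph{A few words about the proofs.}
There are two elementary moves on arboreal presentations that do not change the group: adding a letter, and expanding one letter inside the rule of another. They are non-commutative versions of the matrix operations used by Franks \cite{Franks} to classify shifts of finite type up to flow equivalence. Both are even equivalences, but they only involve positive words. The first half of the proof shows that, for flexible presentations, positivity is no constraint. It is known that palindromic relations can force the generators of a semigroup to be invertible; compare \cite{CMR}. The new point, Proposition~\ref{prop:key}, is that such a relation can be created by elementary moves, and then left untouched while the other relations are modified at will.

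In the other direction, we use Rubin's theorem, as in \cite{Brin,GLU3}, to realise an isomorphism by a homeomorphism. We are left with two expanding maps that generate the same germs on an ordered Cantor set. We connect them by a chain of first return maps, and check that each step is an even equivalence. This is an ordered form of the theory of Parry and Sullivan \cite{PS}. The time change that we use comes from \cite{BH,MM}, and the factorisation that follows it is modelled on Williams' strong shift equivalence \cite{Williams}.

\paragraph{Organisation of the article.}
Section~\ref{sec:arboreal} defines the groups and the elementary moves, and Section~\ref{sec:AC} deals with even equivalences. The two implications of Theorem~\ref{thm:main} are proved in Sections~\ref{sec:flexibility} and~\ref{sec:rigidity}, which are independent of each other. The applications are deduced in Section~\ref{sec:applications}.

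\section{Arboreal presentations and their mapping class groups}\label{sec:arboreal}

We treat two cases at once. In the \emph{braided case}, $\zeta$ is a central symbol of infinite order. In the \emph{unbraided case}, $\zeta=1$, everything said about weights and punctures is to be ignored, and $\amod(\varphi,w)$ is also written $T(\varphi,w)$.

\subsection{Construction}\label{sec:construction}

A \emph{word} over a finite alphabet $\cA$ is an expression $a_1\cdots a_l\zeta^k$ with $a_i\in\cA$, $l\geq1$ and $k\geq0$. We call $l$ its \emph{length} and $k$ its \emph{weight}. Let $\varphi$ assign a word $\varphi(a)$, the \emph{rule} of $a$, to each letter $a$. An \emph{expansion} of a word is obtained by replacing, finitely many times, an occurrence of a letter with its rule. We say that $\varphi$ is an \emph{arboreal presentation} if every letter has an expansion of length at least two and, in the braided case, of positive weight.

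The expansions of a word $u$ correspond to finite initial parts of an infinite labelled planar forest: its roots are the letters of $u$, and the children of a vertex labelled $a$ are the letters of $\varphi(a)$. Taking unions, we see that two expansions of $u$ have a common expansion. So having a common expansion is a congruence on words, and we denote the quotient semigroup by $M(\varphi)$. We also set
$$P(\varphi)=\langle \cA\mid \varphi(a)a^{-1}\ (a\in\cA)\rangle,$$
and we denote by $G(\varphi)$ the quotient of $F(\cA)\times\langle\zeta\rangle$ by these relators, where $F(\cA)$ is the free group.

\begin{lemma}\label{lem:group}
The semigroup $M(\varphi)$ is a group as soon as it becomes one after setting $\zeta=1$. If it is a group, then the natural map $M(\varphi)\to G(\varphi)$ is an isomorphism.
\end{lemma}

\begin{proof}
Multiplication by $\zeta$ is injective on $M(\varphi)$ by definition, and it is surjective because every word has an expansion of positive weight. Hence, if the equations $xz=y$ and $zx=y$ can be solved for $z$ up to a power of $\zeta$, then they can be solved exactly, and $M(\varphi)$ is a group. In this case the letters and the central element $1\cdot\zeta$ define a morphism $G(\varphi)\to M(\varphi)$, which is inverse to the natural map.
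\end{proof}

For each letter $a$, fix an oriented disc $\Pi_a$, the \emph{polygon of type $a$}, whose number of punctures is the weight of $\varphi(a)$. Its boundary carries disjoint arcs: a top arc, and bottom arcs labelled from left to right by the letters of $\varphi(a)$. Given a word $w$, define $\Pi_w$ from $w$ in the same way, with no top arc. Starting from $\Pi_w$, glue a copy of $\Pi_a$ along its top arc to every free arc labelled $a$, and iterate. This produces a surface $\mathscr S(\varphi,w)$. A \emph{cone of type $a$} is a copy of $\Pi_a$ together with all the polygons below it. There is a \emph{canonical homeomorphism} between any two cones of the same type.

\begin{definition}
A homeomorphism of $\mathscr S(\varphi,w)$ is \emph{asymptotically rigid} if, outside finitely many polygons, it is given by canonical homeomorphisms between cones. The isotopy classes of those that preserve the orientation form the group $\amod(\varphi,w)$.
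\end{definition}

Let $A$ be a finite-state tree. Take as letters the types of its infinite hanging subtrees. For a vertex of type $a$, let $\varphi(a)$ list the types of the infinite subtrees hanging at its children, with weight one plus the number of vertices in the finite ones. Define $w$ from the root in the same way. Then $\amod(\varphi,w)$ is the group $\amod(A)$ of \cite{GLU1}. Indeed, far from the root, an element of $\amod(A)$ induces planar isomorphisms between hanging subtrees; such isomorphisms are unique; and a homeomorphism between once-punctured polygons is determined up to isotopy by its action on the sides.

Conversely, assume that $w$ and the rules of $\varphi$ have positive weights, and that the rules have pairwise distinct lengths. In the tree dual to the polygons, attach $k-1$ leaves to each vertex whose polygon has $k$ punctures, to the right of its other children. The types can be read from the resulting tree $A$, so $\amod(A)=\amod(\varphi,w)$.

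\subsection{Action on the ends}

For a word $u$, let $X_u$ denote the space of ends of its forest. This is a Cantor set, ordered from left to right. Let $\overline X_u$ denote the compact space obtained by adding to $X_u$, as isolated points, the punctures of $\mathscr S(\varphi,u)$. We also use the word \emph{cone} for the set of ends of a cone. A map between open subsets of $X_u$ and $X_v$ is \emph{locally rigid} if it is given near each point by a canonical homeomorphism. We will often use the following observation.

\begin{itemize}
\item[$(\ast)$] A canonical homeomorphism between two distinct cones fixes no puncture and at most one end.
\end{itemize}

Indeed, the two cones are disjoint or strictly nested. As a consequence, the germ of a canonical homeomorphism on $X_u$ determines its germ on $\overline X_u$. A locally rigid homeomorphism $f:X_u\to X_v$ therefore induces a bijection from all but $i$ of the punctures of $\overline X_u$ to all but $j$ of the punctures of $\overline X_v$, for some finite $i,j$. Its \emph{index} $\ind(f)=i-j$ is well-defined, and it is additive under composition and disjoint union. An \emph{isomorphism} $X_u\to X_v$ is an increasing locally rigid homeomorphism of index zero.

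\begin{lemma}\label{lem:intervals}
If $u=v$ in $M(\varphi)$, there is an isomorphism $X_u\to X_v$. If $f:X_u\to X_v$ is an increasing locally rigid homeomorphism, then $u=v\zeta^{\ind(f)}$ in $G(\varphi)$.
\end{lemma}

\begin{proof}
A common expansion gives an isomorphism. Conversely, partition $X_u$ into finitely many cones on which $f$ is canonical. These cones and their images give expansions $u_0\zeta^i$ of $u$ and $u_0\zeta^j$ of $v$, and $\ind(f)=i-j$.
\end{proof}

The group $\amod(\varphi,w)$ acts on $\overline X_w$. Two discs with the same number of punctures are homeomorphic, so the image $\Gamma(\varphi,w)$ of $\amod(\varphi,w)$ in $\mathrm{Homeo}(X_w)$ consists of all the locally rigid homeomorphisms of index zero that preserve the cyclic order. For the same reason, every automorphism of the set of ends of a cone comes from a mapping class supported in this cone. The kernel of $\amod(\varphi,w)\to\Gamma(\varphi,w)$ is trivial in the unbraided case. In the braided case it is the group $B_\infty$ of compactly supported braids, as in \cite[Section~2]{GLU1}.

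\subsection{Elementary moves}

The \emph{elementary moves} are the following operations, their inverses, and the renaming of letters.
\begin{itemize}
\item[(E1)] Add a letter whose rule is a word in the old letters.
\item[(E2)] In the rule of $a$, replace one occurrence of a letter $b\neq a$ with $\varphi(b)$.
\end{itemize}
They send arboreal presentations to arboreal presentations. Being Tietze transformations, they induce isomorphisms between the semigroups $M$ and between the groups~$G$.

\begin{lemma}\label{lem:moves}
Assume that $M(\varphi)$ is a group. If a sequence of elementary moves, possibly empty, leads from $\varphi$ to $\psi$ and sends $w$ to a conjugate of $v$ in $G(\psi)$, then $\amod(\varphi,w)\simeq\amod(\psi,v)$.
\end{lemma}

\begin{proof}
Expanding the baseword, or permuting it cyclically, changes neither the surface nor its asymptotically rigid homeomorphisms. Two conjugate elements of the group $M(\varphi)$ can be written as $uu'$ and $u'u$, so $\amod(\varphi,w)$ only depends on the conjugacy class of $w$.

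A move (E1) does not change the surface, once the baseword is written in the old letters. A move (E2) merges each polygon of type $a$ with one of its children, of type $b$. These pairs are disjoint because $a\neq b$. The new cones are old cones, with the same canonical homeomorphisms. Old cones of type different from $b$ are new cones, and so are the cones just below a polygon of type $b$. Hence the asymptotically rigid homeomorphisms are the same before and after the move.
\end{proof}

Conjugation by a reflection also shows that $\amod(\varphi,w)\simeq\amod(\varphi^\op,w^\op)$.

\section{Even Andrews-Curtis equivalence}\label{sec:AC}

A \emph{balanced presentation} $\langle\cX\mid r_x\ (x\in\cX)\rangle$ has a finite set of generators $\cX$, and one relator $r_x\in F(\cX)\times\langle\zeta\rangle$ for each generator. It presents a quotient of $F(\cX)\times\langle\zeta\rangle$. The \emph{Andrews-Curtis moves} are the following operations, their inverses, and the renaming of generators.
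\begin{itemize}
\item[(AC1)] Replace $r_x$ with $r_xr_y$, where $y\neq x$.
\item[(AC2)] Conjugate a relator.
\item[(AC3)] Apply $x\mapsto xg$ or $x\mapsto gx$ to all the relators, where $g\in F(\cX\setminus\{x\})\times\langle\zeta\rangle$.
\item[(AC4)] Add a generator $x$ with $r_x=x^{-1}$.
\item[(AC5)] Invert a relator, or apply $x\mapsto x^{-1}$ to all the relators.
\end{itemize}
An \emph{equivalence} is a sequence of such moves. It is \emph{even} if it contains an even number of moves (AC5). It induces an isomorphism between the presented groups, which fixes $\zeta$, and we say that it sends $(P,w)$ to $(Q,v)$ if this isomorphism sends $w$ to $v$. Let $d(P)=\det(-E)$, where $E$ is the matrix of the exponent sums of the generators in the relators. This integer is preserved by (AC1)--(AC4) and changes sign under (AC5). So an equivalence from $P$ to $Q$ is automatically even if $d(P)=d(Q)\neq0$.

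\begin{remark}\label{rem:mirror}
In the unbraided case, $P(\varphi^\op)$ is evenly equivalent to $P(\varphi)$: invert all the generators and all the relators, and conjugate the relators.
\end{remark}

We call \emph{Tietze moves} the following operations, their inverses, and renamings.
\begin{itemize}
\item[(T1)] Add a generator $x$ with $r_x=gx^{-1}$, where $g$ does not involve $x$.
\item[(T2)] Multiply a relator by an element of the normal closure of the other relators.
\end{itemize}
They are products of moves (AC1)--(AC4). An elementary move on $\varphi$ induces a Tietze move on $P(\varphi)$.

\begin{lemma}\label{lem:Tietze}
Every even equivalence can be replaced with a sequence of Tietze moves that induces the same isomorphism up to an inner automorphism.
\end{lemma}

\begin{proof}
For any two relators $r,q$ and any element $g$, three moves (T2) give
\begin{equation}\label{eq:swap}
(r,q)\to(r,\,qg^{-1}rg)\to(gq^{-1}g^{-1},\,qg^{-1}rg)\to(gq^{-1}g^{-1},\,g^{-1}rg).
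\end{equation}
Applying \eqref{eq:swap} twice with $g=1$ inverts both relators. Applying it with $g$, and then backwards with $1$, gives $(g^{-1}rg,\,gqg^{-1})$.

Let $g,h$ be elements that do not involve the generator $x$. Add a generator $x'$ with relator $q=g^{-1}xh^{-1}x'^{-1}$, and use it to replace $x$ with $gx'h$ in the old relators. Apply \eqref{eq:swap} to $(r_x,q)$. The relator of $x$ becomes $gx'hx^{-1}$, so we can remove $x$ and rename $x'$ as $x$. We have performed the substitution $x\mapsto gxh$, followed by $r_x\mapsto g^{-1}r_xg$.

Now fix a generator $y$, and do this with $g=y$ and $h=y^{-1}$ for all $x\neq y$ in turn. The substitutions conjugate every relator by $y$, and each $r_x$ with $x\neq y$ is conjugated back. So only $r_y$ has been conjugated, and the induced automorphism is inner. By the first paragraph, this conjugation can be transferred to any other relator. Thus we can realise (AC2), and hence (AC3). The moves (AC1) and (AC4) are Tietze moves.

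It remains to deal with (AC5). Let $P^-$ denote $P$ with an additional generator $x$ and the relator $r_x=x$. Suppose that $P'$ and $P$ differ by a move (AC5), and add to $P'$ a generator $x$ with relator $x^{-1}$. We then reach $P^-$ by inverting two relators or two generators. The former operation was realised above. The latter is a product of moves (AC3), by the same computation \eqref{eq:swap} with $g=1$. Similarly, $(P^-)^-$ can be moved to $P$. Since Tietze moves on $P$ can be performed on $P^-$, it follows by induction that an equivalence from $P$ to $Q$ can be replaced with Tietze moves from $P$ to $Q$ if it is even, and to $Q^-$ otherwise.
\end{proof}

\section{Construction of isomorphisms}\label{sec:flexibility}

The goal of this section is the following statement. Together with Lemma~\ref{lem:moves}, it proves the ``if'' part of Theorem~\ref{thm:main}.

\begin{thm}\label{thm:flexibility}
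Let $\varphi$ and $\psi$ be flexible. Every isomorphism $G(\varphi)\to G(\psi)$ induced by an even equivalence is, up to an inner automorphism, induced by a sequence of elementary moves from $\varphi$ to $\psi$.
\end{thm}

\subsection{Block form}

Let $\cY$ be a finite set, and consider the alphabet formed by a letter $e$ and by letters $a_y$ for $y\in\cY\sqcup\{x\}$. The words $t:=e$ and $y:=a_ye$ are called \emph{blocks}. A \emph{block word} is a product of blocks, possibly empty, times a non-negative power of $\zeta$. We say that $\varphi$ is in \emph{block form} if
$$\varphi(e)=e\cdot txt\,\zeta=e\,e\,a_x\,e\,e\,\zeta\qquad\text{and}\qquad\varphi(a_y)=eV_y\quad(y\in\cY\sqcup\{x\})$$
for some block words $V_y$. Any choice of the $V_y$ defines an arboreal presentation.

If $V$ is a block word, then the occurrences of $e$ in $eV$ are exactly the letters that precede the beginning of $V$, its end, or a junction of two blocks. Consequently:
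\begin{itemize}
\item[$(\ast\ast)$] expanding one letter of $eV$ amounts either to inserting $txt\zeta$ at an arbitrary position in the sequence of blocks of $V$, or to replacing a block $y\neq t$ with $tV_yt$.
\end{itemize}
The relation $txt\zeta=1$ makes $t$ and $\zeta$ invertible and gives $x=t^{-2}\zeta^{-1}$. So the monoid of block words modulo this relation is
$$\cW(\cY):=\text{the submonoid of $F(\{t\}\cup\cY)\times\langle\zeta\rangle$ generated by $t^{\pm1}$, $\zeta^{\pm1}$ and $\cY$}.$$

\begin{definition}
A \emph{system} $S$ on $\cY$ is a family of relations $1=W_0$ and $y=W_y$ ($y\in\cY$), whose right-hand sides belong to $\cW(\cY)$. We denote by $N(S)$ the corresponding quotient monoid of $\cW(\cY)$, and by $P(S)$ the balanced presentation on $\{t\}\cup\cY$ with relators $r_t=W_0$ and $r_y=W_yy^{-1}$. Two systems are \emph{equivalent} if they differ by the following operations and their inverses.
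\begin{itemize}
\item[(S1)] Add a new element $y$ to $\cY$, with a relation $y=W$ where $W$ does not involve $y$.
\item[(S2)] Replace the right-hand side of one relation with an element that is equal to it in the quotient \emph{monoid} of $\cW(\cY)$ by the other relations.
\end{itemize}
The system of a presentation in block form is given by $W_y=tV_yt$ and $W_0=t^2V_xt^2\zeta$.
\end{definition}

Notice that, over $\cW(\cY)$, the relation $1=W_0$ is equivalent to $x=tV_xt$.

\begin{lemma}\label{lem:systems}
Every system $S$ comes from some $\varphi$ in block form, and presentations with equivalent systems are related by elementary moves. Moreover $M(\varphi)\simeq N(S)$, and the natural identification of $G(\varphi)$ with the group presented by $P(S)$ is induced by an even equivalence.
\end{lemma}

\begin{proof}
The first assertion holds because $t$ and $\zeta$ are invertible in $\cW(\cY)$. By $(\ast\ast)$, applying inside $V_y$ the relation $txt\zeta=1$, or a relation $z=tV_zt$ with $z\neq y$, is a move (E2) or its inverse. This shows that the choice of the $V_y$ does not matter, and that (S2) is realised by elementary moves. Clearly (S1) is realised by (E1).

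By $(\ast\ast)$ again, $V\mapsto eV$ induces an injection $N(S)\to M(\varphi)$. It is onto, as one sees by expanding once all the letters of a word other than $e$. Since $(eV)(eV')=e(VtV')$ and $t$ is invertible, $eV\mapsto tV$ is an isomorphism $M(\varphi)\to N(S)$.

Finally, moves (AC3) replace the generators of $P(\varphi)$ with $t$, the elements of $\cY$, and $x':=t^2x\zeta$. The relator of $t$ is then $x'$, and we use it to erase $x'$ from the other relators. The relator of $y\in\cY$ becomes $W_yy^{-1}$, and that of $x'$ becomes $tV_xt^3\zeta$, which we conjugate to $W_0$. Reading \eqref{eq:swap} backwards changes $(x',W_0)$ into $(W_0,x'^{-1})$, and we remove $x'$.
\end{proof}

\begin{lemma}\label{lem:block}
Every flexible presentation can be changed by elementary moves into a presentation in block form in which $t$ represents the identity.
\end{lemma}

\begin{proof}
Let $\varphi(e)=eue$. We first reach a block form with the same letter $e$.

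Since $M(\varphi)$ is a group, every letter is equal to a word of the form $eu'e$. It therefore has an expansion that begins and ends with $e$. In other words, starting from any letter $a\neq e$ and repeatedly taking the first letter of the rule, we arrive at $e$, necessarily without returning to $a$. The same holds for last letters. So moves (E2) can make $\varphi(a)$ begin and end with $e$. They can also give it positive weight: it suffices to expand along a shortest chain of descendants from $a$ to a letter whose rule has positive weight.

Add a letter $b$ with rule $u$, and change the rule of $e$ into $ebe$. By the previous paragraph, and after expanding an $e$ if necessary, we may assume that $\varphi(b)=eu'e\zeta$ for some word $u'$. Expand $b$ in the rule of $e$, add a letter $a_x$ with rule $u'$, and contract $u'$. Now $\varphi(e)=eea_xee\zeta$.

Next, make all the other rules begin and end with $e$. In these rules, replace each maximal run $\rho$ of two or more letters different from $e$ with a new letter whose rule is $\rho$. Finally, expand once each letter of these new rules. At this point every rule begins and ends with $e$, and contains no two consecutive letters different from $e$. This is a block form.

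It remains to change $e$. Choose a block word $K$ in $t,x,\zeta$ such that $L:=t^2Kt^2$ equals $t^{-1}$ in $\cW(\cY)$. As $K$ is invertible in $\cW(\cY)$, Lemma~\ref{lem:systems} allows us to assume that $V_x=Kt^2V't^2K$, where $V'$ contains at least one block and hence ends with the letter $e$. Write $V'=V''e$ and $E=eL$. Expanding $a_x$ in the rule of $e$ gives
$$\varphi(e)=e\,t^2V_xt^2\zeta=eLV'L\zeta=EV''E\zeta .$$
Add a letter $e'$ with rule $E$, and change the rule of $e$ into $e'V''e'\zeta$. Then expand the first and the last letter of $\varphi(e')=E$, which are both equal to $e$. The rule of $e'$ now has the form $e'u''e'$, and $e'=tL=1$ in the group. We conclude by applying the first part of the proof to $e'$.
\end{proof}

\subsection{Removing the positivity constraint}

Write $\cY=\{y_1,\dots,y_k\}$, and let $U\in\cW(\cY)$ have the form
\begin{equation}\label{eq:U}
U=y_1\cdots y_k\,U'\,y_k\cdots y_1,\qquad U'\in\cW(\cY).
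\end{equation}
In a monoid, if a product $pqp$ is invertible, then $p$ has a left and a right inverse, so $p$ and $q$ are invertible. Let $z$ be a new symbol. The relation $UzU=1$ therefore makes $z$ and all the $y_i$ invertible, and
$$\cW(\cY\cup\{z\})/(UzU=1)\ =\ F(\{t\}\cup\cY)\times\langle\zeta\rangle,\qquad z=U^{-2}.$$
For $g$ in this group, let $[g]\in\cW(\cY\cup\{z\})$ denote any representative. To a balanced presentation $Q$ on $\{t\}\cup\cY$, with relators $q_t$ and $q_y$, we associate the system
$$R_U(Q):\qquad 1=UzU,\qquad z=[U^{-1}q_tU^{-1}],\qquad y=[q_yy]\quad(y\in\cY).$$
In the presence of the first relation, the others are equivalent to $q_t=1$ and $q_y=1$, and the quotient monoids are groups. Consequently, changing a representative, or performing a move (T2) on $Q$, changes $R_U(Q)$ by an operation (S2).

\begin{prop}\label{prop:key}
Let $S,S'$ be two systems on $\cY$ such that $N(S)$ and $N(S')$ are groups. If $P(S)$ and $P(S')$ are related by moves \emph{(T2)}, then $S$ and $S'$ are equivalent through operations that remove no element of $\cY$.
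\end{prop}

\begin{proof}
The monoids $N(S)$ and $N(S')$ are the groups presented by $P(S)$ and $P(S')$, so they are the same quotient of $\cW(\cY)$. Choose $U'$ in \eqref{eq:U} so that $U=1$ in this group. By the discussion above, it suffices to show that $S$ is equivalent to $R_U(P(S))$, since the same argument applies to $S'$. The relations $y=W_y$ will not be modified, and we omit them from the notation.

Add two elements $c,d$ with the relations $c=1$ and $d=1$, and insert them around $W_0$:
$$1=cdW_0dc,\qquad c=1,\qquad d=1.$$
The first two relations imply that $dW_0dc=1$, so we may pass to
$$1=cdW_0dc,\qquad c=1,\qquad d=dW_0dc.$$
Now consider the monoid defined by all these relations except $c=1$. In this monoid, the first relation shows that $c$ is invertible, and the first and third relations give $cd=1$. Hence $d=c^{-1}$ and $W_0=1$. So all the relations of $S$ hold, and in particular $U=1$. We may therefore pass to
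$$1=cdW_0dc,\qquad c=U,\qquad d=dW_0dc.$$
Add $z$ with the relation $z=dW_0d$, and use it to rewrite the system as
$$1=czc,\qquad c=U,\qquad d=zc,\qquad z=dW_0d.$$
Substitute $zc$ for $d$ in the last relation, and remove $d$. Then substitute $U$ for $c$, and remove $c$. What remains is
$$1=UzU,\qquad z=zU\,W_0\,zU.$$
The first relation gives $zU=U^{-1}$, so this system is $R_U(P(S))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flexibility}.]
By Lemma~\ref{lem:block}, we may assume that $\varphi$ and $\psi$ are in block form, with systems $S$ and $S'$, and that $t=1$ in both groups. Let $\theta$ denote our isomorphism. By Lemmas~\ref{lem:systems} and~\ref{lem:Tietze}, after composing with an inner automorphism, $\theta$ is induced by Tietze moves from $P(S)$ to $P(S')$.

\begin{claim}
These moves can be chosen so that $t$ is never removed or renamed.
\end{claim}

Add to $P(S)$ a generator $s$ with relator $ts^{-1}$, and replace $t$ with $s$ in the old relators. These now imply that $s=1$, so the relator of $s$ can be changed into $t$. By \eqref{eq:swap}, the pair $(r_t,t)$ can then be replaced with $(t^{-1},r_t)$. We obtain the disjoint union of $\langle t\mid t^{-1}\rangle$ and a copy of $P(S)$. Do the same with $P(S')$, and perform the given moves between the two copies. This proves the claim.

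Give a fresh name to each generator that is created along the way, renaming the symbols of $S'$ accordingly. We can perform all the additions of generators at the beginning, in their original order, and all the removals at the end, in their original order. The moves (T2) remain valid. We obtain presentations $P_+$ and $P'_+$ on the same generators, related by moves (T2), which come from $P(S)$ and $P(S')$ respectively by moves (T1) that add generators.

Each time a generator $y$ with relator $gy^{-1}$ is added to $P(S)$, add to $S$ a relation $y=W$, where $W$ is equal to $g$ in the group presented so far. Such a $W$ exists because the monoid of the system is a group, and this remains true after the addition. We obtain a system $S_+$, equivalent to $S$, such that $P(S_+)$ is related to $P_+$ by moves (T2). Define $S'_+$ similarly. By Proposition~\ref{prop:key}, $S_+$ and $S'_+$ are equivalent.

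Thus $S$ and $S'$ are equivalent, and Lemma~\ref{lem:systems} provides elementary moves from $\varphi$ to $\psi$. The passage from $S_+$ to $S'_+$ sends every generator to itself, as does the passage from $P_+$ to $P'_+$. So the induced isomorphism is $\theta$.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

We now prove the ``only if'' part of Theorem~\ref{thm:main}, in the following more general form.

\begin{thm}\label{thm:rigidity}
Assume that $M(\varphi)$ and $M(\psi)$ are groups, in which $w$ and $v$ are central. If $\amod(\varphi,w)\simeq\amod(\psi,v)$, then an even equivalence sends $(P(\varphi),w)$ to $(P(\psi),v)$ or to $(P(\psi^\op),v^\op)$.
\end{thm}

The assumptions on $\varphi,\psi,w,v$ are in force throughout the section.

\subsection{Isomorphisms are spatial}

A \emph{gap} of an ordered, or cyclically ordered, Cantor set is a pair of consecutive points. Collapsing the gaps of the cyclically ordered set $X_w$ gives a circle, on which $\Gamma(\varphi,w)$ acts faithfully. The part of $X_w$ between two gaps can be identified with some $X_u$, and its automorphisms extend by the identity to elements of $\Gamma(\varphi,w)$.

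\begin{lemma}\label{lem:transitive}
Let $u$ be a word.
\begin{itemize}
\item[(i)] If $p\in X_u$ is neither the minimum nor the maximum, then its orbit under the automorphisms of $X_u$ is dense.
\item[(ii)] Some automorphism of $X_u$ has a non-trivial germ at the minimum.
\item[(iii)] Every locally rigid germ between points of $X_w$ is the germ of an element of $\Gamma(\varphi,w)$.
\end{itemize}
\end{lemma}

\begin{proof}
We use Lemma~\ref{lem:intervals} repeatedly.

(i) Expand $u$ to $u_1u_2u_3$ with $p\in X_{u_2}$. A given cone corresponds to a letter $a$ in an expansion $u'au''$ of $u$, where $u'$ and $u''$ may have length zero. Choose words $g,g'$ such that $u'g=u_1$ and $g'u''=u_3$ in the group. Then $gu_2g'=a$. Applying isomorphisms to the two outer factors of $u_1u_2u_3$, and then to the middle factor of $u'(gu_2g')u''$, sends $p$ into the given cone.

(ii) Some type repeats along the leftmost ray. So $u$ has an expansion $au_1$, where $a$ has an expansion $au_2$. Then $u_2=1$ in the group, so $u_1=u_2u_1$. The resulting isomorphism $X_a\sqcup X_{u_1}\to X_a\sqcup X_{u_2u_1}$ is an automorphism of $X_u$ that maps a leftmost cone canonically onto a smaller one.

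(iii) Two small cones of type $a$ give cyclic permutations $aq$ and $aq'$ of expansions of $w$. Both are conjugate to $w$, hence equal to $w$. So $q=q'$, and the canonical homeomorphism between the cones extends by an isomorphism $X_q\to X_{q'}$.
\end{proof}

The next two lemmas concern the braided case. For $\mathrm{br}T_{n,m}$, a different characterisation of $B_\infty$ is given in \cite{GLU3}.

\begin{lemma}\label{lem:characteristic}
The subgroup $B_\infty$ is the largest normal subgroup of $\amod(\varphi,w)$ whose finitely generated subgroups all have finite cohomological dimension.
\end{lemma}

\begin{proof}
Finitely generated subgroups of $B_\infty$ lie in braid groups on finitely many strands, so $B_\infty$ has this property. Let $N$ be a normal subgroup containing some $g\notin B_\infty$. Then $g$ sends some cone $C$ to a disjoint cone. For all $h_1,h_2$ supported in $C$, we have $[h_1,h_2]=[[h_1,g],h_2]\in N$.

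By Lemma~\ref{lem:transitive}, we can choose $h_1$ displacing a subcone of $C$, and $h_2$ supported in this subcone and moving an end. Then $h=[h_1,h_2]\in N$ moves an end of $C$. The infimum of the ends moved by $h$ is fixed by $h$, with a non-trivial germ. So, up to inverting $h$, there is a cone $D\subset C$ that $h$ maps canonically onto a strictly smaller cone. Choose a cone $D'\subset D$ disjoint from $h(D)$, and a non-trivial commutator $k\in N$ of two braids supported in $D'$. The braids $h^nkh^{-n}$, $n\geq0$, have infinite order and disjoint supports. So $\langle h,k\rangle\leq N$ contains a free abelian group of infinite rank.
\end{proof}

\begin{lemma}\label{lem:Artin}
Let $\rho$ be a surjective morphism from $B_\infty$ to the group of finitely supported permutations of an infinite set $\Omega$. Then $\rho$ is conjugate to the action of $B_\infty$ on the punctures.
\end{lemma}

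\begin{proof}
Let $\sigma_1,\sigma_2,\dots$ be the standard generators. In a finite quotient of $\langle\sigma_j\mid j\geq j_0\rangle$, all the generators have the same image. Indeed, $\sigma_i=\sigma_j$ in the quotient for some $j\geq i+3$. Then $\sigma_i$ commutes with $\sigma_{i+1}$, so they are equal by the braid relation. This equality propagates to the neighbouring generators for the same reason.

Set $s_i=\rho(\sigma_i)$. The supports $D_i$ of the $s_i$ cover $\Omega$ and have the same finite size $d$. For $j\geq i+2$, the permutation $s_j$ preserves $D_i$, and its restriction to $D_i$ does not depend on $j$ by the previous paragraph. So $(s_j)$ converges pointwise to a permutation that moves at most $d$ points and commutes with every $s_i$. This permutation is central, hence trivial. Thus $D_i\cap D_j=\emptyset$ whenever $|i-j|\geq2$.

If $|i-j|=1$ and $s_j$ fixes both $p$ and $s_i(p)$, then the braid relation gives $s_i(p)=p$. So $s_i$ sends $D_i\setminus D_j$ into $D_i\cap D_j$, and $|D_i\cap D_j|\geq d/2$. Set $E_1=D_1\setminus D_2$ and $E_i=D_{i-1}\cap D_i$ for $i\geq2$. It follows that the $E_i$ have size $d/2$ and partition $\Omega$, and that $s_i$ exchanges $E_i$ and $E_{i+1}$ and fixes the other points. Since the action is primitive, the $E_i$ are singletons.
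\end{proof}

We use Rubin's theorem \cite{Rubin} in the following form (see also \cite{BEM}). Suppose that a group acts faithfully on two locally compact Hausdorff spaces without isolated points. Suppose that, in both actions, for every open set $O$ and every $p\in O$, the orbit of $p$ under the elements supported in $O$ is dense in a neighbourhood of $p$. Then the two actions are conjugate by a homeomorphism.

\begin{prop}\label{prop:spatial}
Every isomorphism $\Phi:\amod(\varphi,w)\to\amod(\psi,v)$ admits an equivariant homeomorphism $H:\overline X_w\to\overline X_v$. It preserves or reverses the cyclic order of the ends, and it conjugates the germs at ends of the canonical homeomorphisms of $\varphi$ onto those of $\psi$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:characteristic}, $\Phi$ induces an isomorphism $\Gamma(\varphi,w)\to\Gamma(\psi,v)$. By Lemma~\ref{lem:transitive}(i) and Rubin's theorem, there is an equivariant homeomorphism between the two circles. By $(\ast)$ and Lemma~\ref{lem:transitive}(ii), a point of the circle comes from a gap if and only if some element has a trivial germ on exactly one side of it. So our homeomorphism lifts to an equivariant homeomorphism $H:X_w\to X_v$, which preserves or reverses the cyclic order.

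In the braided case, Lemma~\ref{lem:Artin} extends $H$ by a $B_\infty$-equivariant bijection between the punctures. A permutation is determined by its action by conjugation on finitely supported permutations, so this bijection is equivariant for the whole group.

Let us check continuity. For a mapping class $g$, let $\supp(g)$ consist of the punctures that $g$ moves and of the ends at which its germ is non-trivial. By $(\ast)$ this set is clopen, and $H(\supp(g))=\supp(\Phi(g))$. These sets separate the ends, by Lemma~\ref{lem:transitive}(ii) for the two ends of a gap and by Lemma~\ref{lem:transitive}(i) otherwise. Now suppose that punctures $p_n$ converge to an end $p$, and that $H(p_n)$ converges to $q$, which must be an end. Then $q$ and $H(p)$ belong to the same sets $\supp(\Phi(g))$, so $q=H(p)$. By compactness, $H$ is a homeomorphism.

The assertion about germs follows from Lemma~\ref{lem:transitive}(iii).
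\end{proof}

From now on we fix such an $H$. Replacing $(\psi,v)$ with $(\psi^\op,v^\op)$ if necessary, we assume that $H$ preserves the cyclic order. Replacing $v$ with a cyclic permutation of an expansion, which does not change it in $G(\psi)$, we assume that $H$ is increasing. We identify $\overline X_w$ with $\overline X_v$ through $H$.

\subsection{Markov partitions}

A \emph{standard interval} is a set $X_u$, where $u$ is a word of weight zero over the alphabet of $\varphi$ or over that of $\psi$. Because $M(\varphi)$ and $M(\psi)$ are groups, every standard interval has an increasing locally rigid embedding onto a convex subset of $X_w=X_v$. By Proposition~\ref{prop:spatial}, locally rigid maps between standard intervals of either kind are therefore well-defined, and so are their germs on the punctures. In particular, a locally rigid homeomorphism between finite disjoint unions of standard intervals has an index, which is additive. Notice also that every standard interval has a locally rigid embedding into every other one.

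For a standard interval $I$, choose an increasing locally rigid homeomorphism $f:I\to X_u$, where $u$ is a word of weight zero over the alphabet of $\psi$. Set
$$[I]=u\,\zeta^{\ind(f)}\in G(\psi).$$
By Lemma~\ref{lem:intervals}, this does not depend on $f$.

By a \emph{space} we mean a non-empty finite disjoint union of standard intervals, considered up to locally rigid homeomorphism. A non-empty compact Hausdorff space with a local homeomorphism to a space is again a space. An \emph{interval} in a space $Y$ is a locally rigid embedding of a standard interval into $Y$; we identify it with its ordered image. A locally rigid map $s:Y\to Y$ is \emph{expansive} if some finite clopen partition \emph{separates orbits}, i.e.\ if distinct points have distinct forward itineraries in this partition.

\begin{definition}
A \emph{Markov partition} for $(Y,s)$ is a finite partition of $Y$ into intervals $I_b$, the \emph{pieces}, with the following properties. Each $I_b$ is a concatenation of convex subsets, its \emph{branches}, that $s$ maps increasingly onto pieces $I_{b_1},\dots,I_{b_l}$, in this order. Moreover, the partition of $Y$ into branches separates orbits.
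\end{definition}

The branches are determined by the pieces, since they end exactly at the points that are sent to the maximum of a piece. The map $s$ induces a locally rigid homeomorphism $I_b\to I_{b_1}\sqcup\dots\sqcup I_{b_l}$. If $k\in\Z$ is its index, we set
$$r_b=b_1\cdots b_l\,\zeta^k\,b^{-1}.$$
This defines a balanced presentation. By Lemma~\ref{lem:intervals}, $b\mapsto[I_b]$ defines a morphism from its group to $G(\psi)$, which we call the \emph{marking}.

The main example is the \emph{shift} of $\varphi$. It is defined on $Y_\varphi=\bigsqcup_aX_a$, and it maps the cone at each child of a root canonically onto the corresponding $X_b$. The $X_a$ form a Markov partition, whose presentation is $P(\varphi)$. Likewise the shift of $\psi$ gives $P(\psi)$, marked by the identity.

\begin{lemma}\label{lem:Markov}
An expansive map has Markov partitions refining any given clopen partition. The presentations of any two of its Markov partitions are related by an even equivalence that respects the markings.
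\end{lemma}

\begin{proof}
Order $Y$ as a concatenation of standard intervals. Choose a finite set $Q_0$ of gaps, containing the junctions, such that the complementary intervals refine the given partition, separate orbits, and are each mapped by $s$ increasingly onto a convex set. The map $s$ sends every gap outside $Q_0$ to a gap. After finitely many iterations every gap falls into $Q_0$, since its two points are eventually separated. Add to $Q_0$ the gaps that bound the images of the complementary intervals, together with their iterates until they reach $Q_0$. The resulting finite set of gaps cuts $Y$ into a Markov partition.

Let two Markov partitions be given. Taking $Q_0$ fine enough, we get a third one whose pieces are convex subsets, with the induced order, of pieces of both. So it suffices to compare a Markov partition $\mathcal P$ with such a refinement $\mathcal Q$. Call \emph{cut} a gap inside a piece of $\mathcal P$ that separates two pieces of $\mathcal Q$. If a cut lies inside a branch of $\mathcal P$, then its image is a cut, because $s$ sends the maximum of a piece of $\mathcal Q$ to the maximum of a piece of $\mathcal Q$. After finitely many iterations, every cut separates two branches of $\mathcal P$. Perform the cuts one at a time, in increasing order of this number of iterations. Each cut then separates two branches of the current partition, so it produces a new Markov partition.

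Consider one such step, in which $I_b$ is cut into $I_{b'}$ and $I_{b''}$. Write $r_b=u'u''\zeta^kb^{-1}$ accordingly. Let $j$ be the index of $I_b\to I_{b'}\sqcup I_{b''}$, and let $k',k''$ be the indices of the maps from $I_{b'},I_{b''}$ to the unions of old pieces listed by $u',u''$. Then $k=j+k'+k''$. Add generators $b',b''$ with relators $u'\zeta^{k'}b'^{-1}$ and $u''\zeta^{k''}b''^{-1}$. Change $r_b$ into $b'b''\zeta^jb^{-1}$, substitute $b'b''\zeta^j$ for $b$ in the other relators, and remove $b$. These Tietze moves respect the markings and, by additivity of the index, they give the presentation of the new partition.

Finally, changing the parametrisation of an ordered piece $I_b$ amounts to a substitution $b\mapsto b\zeta^j$, which is a move (AC3) respecting the markings.
\end{proof}

For expansive maps, we write $(Y,s)\approx(Z,\tau)$ if their presentations are related by an even equivalence that respects the markings.

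\begin{lemma}\label{lem:return}
Let $s:Y\to Y$ be locally rigid, let $O\subset Y$ be a clopen set that meets every forward orbit, and let $s_O:O\to O$ be the first return map. Then $s$ is expansive if and only if $s_O$ is, and in this case $(Y,s)\approx(O,s_O)$.
\end{lemma}

\begin{proof}
Return times are locally constant and bounded, so $s_O$ is locally rigid. Assume that $s$ is expansive, and choose a Markov partition refining $\{O,Y\setminus O\}$. No cycle of transitions is contained in $Y\setminus O$, since it would give an orbit avoiding $O$. So Tietze moves eliminate the generators outside $O$ one after the other. The remaining pieces form a Markov partition for $s_O$, and the presentation that we obtain is its presentation.

Conversely, assume that $s_O$ is expansive. Choose a clopen partition of $Y$ that refines $\{O,Y\setminus O\}$, separates the orbits of $s_O$, and on whose parts $s$ is injective. Two points with the same itinerary enter $O$ at the same time and at the same point. By injectivity they are equal.
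\end{proof}

\subsection{Comparing the two shifts}

An expansive map $s:Y\to Y$ is \emph{generating} if, for every locally rigid germ $\gamma$ between points of $Y$, there exist $k,l\geq0$ such that $s^k\gamma=s^l$ as germs. The shifts of $\varphi$ and $\psi$ are generating. In the setting of Lemma~\ref{lem:return}, $s$ is generating if and only if $s_O$ is, as one sees by following orbits until they enter $O$.

An expansive map has only countably many eventually periodic points, so $s^k$ and $s^l$ cannot agree on a non-empty open set unless $k=l$. Hence, for a generating map, $\deg(\gamma)=l-k$ is well-defined. It is locally constant and additive under composition.

\begin{prop}\label{prop:generating}
If $(Y,s)$ and $(Z,\tau)$ are generating, then $(Y,s)\approx(Z,\tau)$.
\end{prop}

\begin{proof}
We begin with a time change.

\begin{claim}\label{claim:time}
We may assume that there is a surjective locally rigid map $\pi:Y\to Z$ such that $\pi s=\tau\pi$.
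\end{claim}

Choose any locally rigid map $\pi_0:Y\to Z$. For $y\in Y$, let $f(y)$ be the degree, with respect to $\tau$, of the germ $\pi_0s\pi_0^{-1}$, where $\pi_0^{-1}$ is the local inverse through $y$. The function $f$ is locally constant. Set $f_n=f+f\circ s+\dots+f\circ s^{n-1}$.

Suppose that $s^ny=y$ with $n\geq1$. Then $f_n(y)$ is the degree of a germ $\gamma$ conjugate to the germ of $s^n$ at $y$. If $f_n(y)\leq0$, then $\gamma$ is trivial or is conjugate to the local inverse of a positive power of $\tau$ at a fixed point of this power. In both cases the fixed point has arbitrarily small neighbourhoods that $\gamma$ maps into themselves; in the second case, take cylinders of a Markov partition. But all the points of a small $s^n$-invariant neighbourhood of $y$ would have the same itinerary, contradicting expansiveness. Hence $f_n(y)>0$.

Choose a Markov partition for $s$ on whose pieces $f$ is constant. Every cycle of its transition graph is followed by a periodic orbit, so it has a positive sum. Therefore $f_n\to+\infty$ uniformly. It follows that $\mu=\min_{n\geq0}f_n$ is locally constant, and that $g:=f+\mu\circ s-\mu$ is non-negative. For a large integer $N$, the locally rigid map $\pi_1(y)=\tau^{N+\mu(y)}\pi_0(y)$ satisfies
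$$\pi_1(sy)=\tau^{N+\mu(sy)+f(y)}\pi_0(y)=\tau^{g(y)}\pi_1(y)\qquad\text{for all }y\in Y.$$
Consider the tower $\{(y,i)\mid0\leq i\leq g(y)\}$, with the map that sends $(y,i)$ to $(y,i+1)$ if $i<g(y)$, and $(y,g(y))$ to $(sy,0)$. Its first return map to $Y\times\{0\}$ is $s$. The clopen set $O=\{(y,i)\mid i<g(y)\}$ also meets every forward orbit, because the sums of $g$ along orbits are unbounded. The map $\pi(y,i)=\tau^i\pi_1(y)$ intertwines the first return map to $O$ with $\tau$. By Lemma~\ref{lem:return}, we may replace $(Y,s)$ with this first return map.

The image $\pi(Y)$ is now clopen and forward invariant. Every point of $Z$ is sent into $\pi(Y)$ by some locally rigid germ, and $\tau$ is generating, so $\pi(Y)$ meets every forward orbit. By Lemma~\ref{lem:return}, we may replace $Z$ with $\pi(Y)$. This proves Claim~\ref{claim:time}.

Next, we factor $\pi$. Suppose that $\pi(y)=\pi(y')$, and let $\gamma$ be the germ from $y$ to $y'$ such that $\pi\gamma=\pi$. Write $s^k\gamma=s^l$. Applying $\pi$ gives $\tau^k\pi=\tau^l\pi$ near $y$, hence $k=l$. Because $s$ is a local homeomorphism, it follows that $s^j\gamma=s^j$ as germs whenever $s^jy=s^jy'$. Consequently, the sets
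$$R_j=\{(y,y')\mid\pi(y)=\pi(y'),\ s^jy=s^jy'\}$$
form an increasing open cover of the compact set $R=\{(y,y')\mid\pi(y)=\pi(y')\}$. So $R_J=R$ for some $J$. The same germs show that the $R_j$-saturation of an open set is open.

Let $Y_j\subset Z\times Y$ be the image of $(\pi,s^j)$. By the previous paragraph, $Y\to Y_j$ is a local homeomorphism, and hence so is the projection $Y_j\to Z$. This makes $Y_j$ a space. The maps
$$\alpha:Y_j\to Y_{j+1},\ (z,y)\mapsto(z,sy),\qquad\beta:Y_{j+1}\to Y_j,\ (z,y)\mapsto(\tau z,y)$$
are locally rigid. Together they define a self-map of $Y_j\sqcup Y_{j+1}$, whose first return maps to $Y_j$ and to $Y_{j+1}$ are both given by $\tau\times s$. Now $(Y_0,\tau\times s)$ is a copy of $(Y,s)$, and $(Y_J,\tau\times s)$ is a copy of $(Z,\tau)$ because $R_J=R$. Applying Lemma~\ref{lem:return} twice for each $j<J$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigidity}.]
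Apply Proposition~\ref{prop:generating} to the shifts of $\varphi$ and $\psi$. We obtain an even equivalence from $P(\varphi)$ to $P(\psi)$, whose induced isomorphism is $a\mapsto[X_a]$. Write $w=a_1\cdots a_l\zeta^i$ and $v=v_0\zeta^j$, where $v_0$ has weight zero. Since $H$ is a bijection on the punctures, the increasing homeomorphism $X_{a_1}\sqcup\dots\sqcup X_{a_l}\to X_{v_0}$ that it defines has index $j-i$. Therefore $[X_{a_1}]\cdots[X_{a_l}]=v_0\zeta^{j-i}$, which means that $w$ is sent to $v$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Applications}\label{sec:applications}

\subsection{Higman-Thompson groups}

The following lemma is the algebraic form of a classical fact: the two standard spines of a lens space are related by a $3$-deformation.

\begin{lemma}\label{lem:lens}
Let $q\geq1$ and let $k$ be coprime to $q$. In the unbraided case, some even equivalence from $\langle a\mid a^q\rangle$ to itself induces $a\mapsto a^k$.
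\end{lemma}

\begin{proof}
Choose $j,l$ such that $kl-jq=1$. Every matrix of $\mathrm{SL}_2(\Z)$ lifts to an automorphism of the free group, so $F(a,b)$ has a basis $(y,z)$ such that $a=y^kz^j$ and $b=y^qz^l$ in the abelianisation. There we also have $z=a^{-q}b^k$. Consider the presentation $\langle a,b\mid z,b\rangle$. Eliminating $b$ gives $\langle a\mid a^{-q}\rangle$. Passing to the basis $(y,z)$ and eliminating $z$ gives $\langle y\mid y^q\rangle$, where $a=y^k$. Hence some equivalence from $\langle a\mid a^q\rangle$ to $\langle y\mid y^q\rangle$ sends $a$ to $y^k$. It is even, because $d=-q\neq0$ for both presentations.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:HT}.]
We have $T_{n,m}=T(\varphi_n,a^m)$, where $\varphi_n(a)=a^n$. This pair is unchanged by $\op$. The semigroup $M(\varphi_n)$ is the group $\Z/(n-1)$, and $P(\varphi_n)=\langle a\mid a^{n-1}\rangle$.

If $T_{n,m}\simeq T_{r,s}$, then Theorem~\ref{thm:rigidity} gives an isomorphism $\Z/(n-1)\to\Z/(r-1)$ that sends $m$ to $s$. So $n=r$ and $\gcd(m,n-1)=\gcd(s,n-1)$. Conversely, under these conditions there is an integer $k$ coprime to $n-1$ such that $km\equiv s$ modulo $n-1$. If $n=2$, Lemma~\ref{lem:moves} applies directly. If $n\geq3$, then $\varphi_n$ is flexible, and we conclude from Lemma~\ref{lem:lens} and Theorem~\ref{thm:main}.
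\end{proof}

\begin{remark}
Taking $m=s=n-1$, the proof shows that every unit of $\Z/(n-1)$ is induced, on the classes of clopen intervals, by an automorphism of $T_{n,n-1}$. In other words, the morphism from $\mathrm{Out}(T_{n,n-1})$ to $(\Z/(n-1))^\times$ studied by Olukoya is onto, which was left open in \cite{Olukoya}. The threshold $n\geq3$ in Definition~\ref{def:flexible} matches a known contrast: $\mathrm{Out}(T_{2,1})$ has order two \cite{Brin}, whereas $\mathrm{Out}(T_{n,m})$ is infinite for $n\geq3$ \cite{BG,Olukoya}.
\end{remark}

\subsection{Braided Higman-Thompson groups}

\begin{proof}[Proof of Theorem~\ref{thm:brHT}.]
We have $\mathrm{br}T_{n,m}=\amod(\varphi,w)$, where $\varphi(a)=a^n\zeta$ and $w=a^m\zeta$. This pair is unchanged by $\op$. By Lemma~\ref{lem:group}, $M(\varphi)$ is the infinite cyclic group generated by $a$, in which $\zeta=a^{1-n}$ and $w=a^{m-n+1}$. If $\mathrm{br}T_{n,m}\simeq\mathrm{br}T_{r,s}$, then Theorem~\ref{thm:rigidity} gives an automorphism of $\Z$ that sends $1-n$ to $1-r$, since it fixes $\zeta$, and that sends $m-n+1$ to $s-r+1$. As $1-n$ and $1-r$ are both negative, this automorphism is the identity. Hence $(n,m)=(r,s)$.
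\end{proof}

\subsection{Arbitrary balanced presentations}

\begin{proof}[Proof of Theorem~\ref{thm:universal}.]
Let $P$ be a balanced presentation on $\cY=\{y_1,\dots,y_k\}$ whose relators do not involve $\zeta$. Let $P_1$ be obtained by adding a generator $t$ with relator $t^{-1}$. Set $U=y_1\cdots y_ky_k\cdots y_1$, and let $\varphi_P$ be a presentation in block form whose system is $R_U(P_1)$. It can be computed from $P$, since the relation $UzU=1$ provides explicit representatives for the inverses of the generators. Appending copies of $txt\zeta$ to the words $V_y$, we arrange that the rules have positive weights and pairwise distinct lengths. We take the baseword $w=txt\zeta$, which is trivial in $G(\varphi_P)$. By Section~\ref{sec:construction}, there is an explicit finite-state tree $A(P)$ such that $\amod(A(P))=\amod(\varphi_P,w)$. We set $T(P)=T(\varphi_P,w)$.

The monoid of $R_U(P_1)$ is a group, so $\varphi_P$ is flexible by Lemma~\ref{lem:systems}. Let us check that $P(\varphi_P)$ is evenly equivalent to $P$. By the same lemma, we may start from $P(R_U(P_1))$. Substitute $U^{-1}zU^{-1}$ for $z$, so that the relator of $t$ becomes $z$, and erase $z$ from the other relators. The relators of the $y_i$ become those of $P$, and the relator of $z$ becomes $U^{-1}t^{-1}U$, which we conjugate to $t^{-1}$. Reading \eqref{eq:swap} backwards changes $(z,t^{-1})$ into $(t^{-1},z^{-1})$, and we remove $t$ and $z$.

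If $P$ and $Q$ are evenly equivalent, then so are $P(\varphi_P)$ and $P(\varphi_Q)$. The basewords are trivial, so Theorem~\ref{thm:main} gives both isomorphisms. Conversely, assume that one of the two isomorphisms holds. Apply Theorem~\ref{thm:rigidity}, set $\zeta=1$, and use Remark~\ref{rem:mirror}. We find that $P$ and $Q$ are evenly equivalent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:undecidable}.]
We use Markov's device of adding trivial relators. Given a finite presentation $\langle x_1,\dots,x_k\mid r_1,\dots,r_l\rangle$ of a group $G$, consider two balanced presentations on the generators $x_1,\dots,x_k,y_0,\dots,y_l$. The first one, $P$, has the relators $r_1,\dots,r_l$ and $k+1$ trivial relators. The second one, $Q$, has the relators $x_1,\dots,x_k$ and $l+1$ trivial relators.

If $G$ is trivial, moves (T2) turn $k$ trivial relators of $P$ into $x_1,\dots,x_k$, and then turn the $r_i$ into trivial relators. Relators can be permuted by \eqref{eq:swap} and (AC5), and the parity can be corrected by inverting a trivial relator. So $P$ and $Q$ are evenly equivalent. If $G$ is not trivial, then the groups $G\ast F_{l+1}$ and $F_{l+1}$ presented by $P$ and $Q$ have different ranks, by Grushko's theorem.

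By Theorem~\ref{thm:universal}, it follows that $\amod(A(P))\simeq\amod(A(Q))$ if and only if $G$ is trivial. By the Adian-Rabin theorem \cite{Rabin}, no algorithm decides whether a finite presentation defines the trivial group.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:AC}.]
Since $d(P)=1=d(\emptyset)$, every equivalence from $P$ to $\emptyset$ is even. The conclusion follows from Theorem~\ref{thm:universal}.
\end{proof}

\end{document}
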